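\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcounter{cl}[theorem]
\newtheorem{claim}[cl]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZF}{\mathrm{ZF}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\AD}{\mathrm{AD}}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\OD}{\mathrm{OD}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\Ult}{\operatorname{Ult}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\clo}{\operatorname{cl}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
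\newcommand{\cH}{\mathcal{H}}
\newcommand{\Pot}{\mathcal{P}}
\newcommand{\cat}{{}^\frown}
\newcommand{\pure}[1]{\langle #1\rangle}

\begin{document}
\title[A converse to the derived model theorem]{A converse to the derived model theorem when all sets are universally Baire}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
M\"uller showed that the Axiom of Determinacy, together with the universal Baireness of all sets of reals, is as strong as a limit of Woodin cardinals and strong cardinals. Her proof reduces to a small model of determinacy and analyzes it with hod mice. We prove a structural form of this result for arbitrary models. If $V$ satisfies the theory, then $\omega_1^V$ is a limit of Woodin cardinals and of strong cardinals in a set generic extension of $\HOD$, and the derived model of this extension has exactly the reals and the sets of reals of $V$. The proof uses a Radin forcing and no fine structure. It also gives the corresponding result for $\AD_\bR$.
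\end{abstract}
\maketitle

\section{Introduction}

Woodin's derived model theorem produces a model of determinacy from a limit $\lambda$ of Woodin cardinals, see \cite{St09}. Woodin also proved a converse, which represents models of $\AD^+$ by derived models of models of $\ZFC$, see \cite{StTr}. Further large cardinals below $\lambda$ give the derived model further structure. If $\lambda$ is a limit of ${<}\lambda$-strong cardinals, then all of its sets of reals are Suslin. If $\lambda$ is a limit of strong cardinals, then by work of Larson, Sargsyan and Wilson \cite{LSW} it can be enlarged to a model of $\AD$ in which all sets of reals are universally Baire.

Both hypotheses are optimal in consistency strength. This is due to Steel \cite{StADR} for the first and to M\"uller \cite{Mu25} for the second. Their strong cardinals come from translation procedures, which turn iteration strategies of hod mice into extenders, see also \cite{St08,Zh15,Sa17}. These arguments depend on an analysis of $\HOD$ as in \cite{Sa15}. Accordingly, \cite{Mu25} assumes that there is no model of ``$\AD_\bR+\Theta$ is regular'', and Zhu's realization of determinacy models by premice \cite{Zh15} has a smallness assumption as well. Such an assumption costs nothing in a consistency proof. But it leaves open whether a given model of the theory comes from a limit of Woodin and strong cardinals. We show that its sets of reals always do.

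\begin{theorem}\label{thm:main}
Assume $\ZF+\AD+{}$``all sets of reals are universally Baire'', and let $\lambda=\omega_1$. There is a complete Boolean algebra $\bB$ of $\HOD$ with the following properties.
\begin{enumerate}
\item $\bB$ forces over $\HOD$ that $\lambda$ is a limit of Woodin cardinals and a limit of strong cardinals. If $\cf(\Theta)>\omega$, it also forces that the strong cardinals below $\lambda$ have order type $\lambda$.
\item In a set generic extension of $V$ there are a $\HOD$-generic $H\subseteq\bB$ and a $\HOD[H]$-generic $g\subseteq\Col(\omega,{<}\lambda)$ such that, as computed from $\HOD[H]$,
\[ \bR^*_g=\bR^V\quad\text{and}\quad \Hom^*_g=\Pot(\bR)^V. \]
In particular, $L(\Pot(\bR))^V$ is the derived model $L(\bR^*_g,\Hom^*_g)$.
\end{enumerate}
\end{theorem}

Part (1) gives a new proof of M\"uller's consistency result, and part (2) is a converse to the theorem of Larson, Sargsyan and Wilson. Our model lives in a generic extension and is not a premouse. So we do not recover the additional information in \cite{Mu25} that a countably iterable premouse with these large cardinals exists in the given universe.

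The same argument removes the smallness assumption at the level of Steel's theorem.

\begin{theorem}\label{thm:suslin}
Assume $\ZF+\AD+{}$``all sets of reals are Suslin''. Then the conclusions of Theorem \ref{thm:main} hold with ``${<}\lambda$-strong'' in place of ``strong''.
\end{theorem}

Since $L(\Pot(\bR))$ is recovered exactly, the equiconsistency in \cite{Mu25} extends to every strengthening of the theory by a property of this model. Examples are ``$\Theta$ is regular'' and ``$\Theta$ is measurable in $\HOD$''.

\begin{corollary}\label{cor:transfer}
For every sentence $\varphi$ the following theories are equiconsistent.
\begin{description}
\item[$T_1$] $\ZF+\AD+{}$all sets of reals are universally Baire${}+L(\Pot(\bR))\models\varphi$.
\item[$T_2$] $\ZFC+{}$there is a limit $\lambda$ of Woodin cardinals and of strong cardinals such that the derived model at $\lambda$ satisfies $\varphi$.
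\end{description}
\end{corollary}

Dependent Choice raises the lower bound.

\begin{corollary}\label{cor:dc}
If $\ZF+\DC+\AD+{}$``all sets of reals are universally Baire'' is consistent, then so is $\ZFC+{}$``there is a limit $\lambda$ of Woodin cardinals below which the strong cardinals have order type $\lambda$''.
\end{corollary}

We force over $V$ with a Radin forcing whose points are countable sets. Each point carries an arbitrary label, which we read as a name for a set of ordinals. The measure sequence is made maximal level by level. At a suitable point $u$ of the generic, maximality allows us to replace the label of $u$ by a name for any prescribed set $Y$ in the final model. Universal Baireness makes sense of the modified point in a collapse extension, and the modified point induces an extender whose ultrapower contains $Y$.

Several ingredients are borrowed. The forcing is modeled on Radin forcing \cite{Ra82} and its supercompact version \cite{FW91}. Our maximality condition is a variant of a repeat point, and the proof of the Prikry property follows the usual pattern in \cite{Gi10}. The labels play the role of a Laver function \cite{Lav78}. The plan of Prikry forcing over a determinacy model and passing to $\HOD$ of the generic is Woodin's. Steel used Prikry forcing in his work on $\AD_\bR$ as well. That each level of a hierarchy of sets of reals should contribute one strong cardinal is suggested by the translation procedures.

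\section{Preliminaries and notation}

Trees are on $\omega\times\mu$ for ordinals $\mu$. A set of reals $A$ is \emph{universally Baire} \cite{FMW92} if for every $Z$ there are trees $T_0,T_1$ with $p[T_0]=A$ whose projections are complementary in all $\Col(\omega,Z)$-extensions. It is equivalent to require this for all posets, see \cite[Section 2]{LSW}. If $M\models\ZFC$ and $g\subseteq\Col(\omega,{<}\lambda)$ is $M$-generic, then $\bR^*_g=\bigcup_{\alpha<\lambda}\bR^{M[g\restriction\alpha]}$. The pointclass $\Hom^*_g$ consists of the sets $p[T_0]\cap\bR^*_g$ for pairs $(T_0,T_1)$ which are ${<}\lambda$-absolutely complementing in some $M[g\restriction\alpha]$, $\alpha<\lambda$. A \emph{${<}\lambda$-generic extension} is an extension by a poset of size less than $\lambda$.

From now on $V$ satisfies $\ZF+\AD+{}$``all sets of reals are Suslin'', and $\lambda=\omega_1^V$. By \emph{the universally Baire case} we mean the situation of Theorem \ref{thm:main}.

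\subsection{Consequences of determinacy}

Every relation on $\bR$ can be uniformized, so $\DC_\bR$ holds. We use the basic theory of Wadge ranks and the Coding Lemma freely. Wellorderable sets of reals are countable. Hence a countable set has only countably many $\OD_z$ subsets, for any $z$. Call a set an \emph{image of $\bR$} if $\bR$ maps onto it. Countable choice holds for subsets of such a set.

By theorems of Martin and Woodin $\AD_\bR$ holds, see \cite[Section 9]{St09}. We use this only through Solovay's theorem \cite{So78} that there is an $\OD$ normal fine ultrafilter on $\Pot_{\omega_1}(\bR)$. If $\rho,\rho'\colon\bR\to Y$ are onto, then $\rho[\sigma]=\rho'[\sigma]$ for almost all $\sigma$, by fineness and normality. So every $\OD$ image $Y$ of $\bR$ carries an $\OD$ normal fine ultrafilter on $\Pot_{\omega_1}(Y)$.

\begin{lemma}\label{lem:bound}
If $Y$ is a transitive image of $\bR$, then the subsets of $Y$ which are ordinal definable from $Y$ and an element of $Y$ form an image of $\bR$.
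\end{lemma}
\begin{proof}
Let $A\subseteq\bR$ code $(Y,\in)$, and let $f$ uniformize $\{(x,y)\mid y\notin\OD_{A,x}\}$. Then $f$ is not ordinal definable from $A$ and a real. By Wadge's lemma, every set of reals which is so definable is Wadge reducible to $f$. Apply this to the sets of codes of the subsets in question.
\end{proof}

The next lemma is due to Woodin. We indicate how it follows from the published version, which assumes $\DC$. That version \cite[Section 5]{KW10} says that under $\ZF+\DC+\AD$, for any sets $Z$ and $B$, the supremum $\Theta_{Z,B}$ of the lengths of the $\OD_{Z,B}$ prewellorders of $\bR$ is Woodin in $\HOD_Z$.

\begin{lemma}\label{lem:woodins}
$\Theta$ is a limit of Woodin cardinals of $\HOD$.
\end{lemma}
\begin{proof}
Let $A$ be a prewellorder of $\bR$, and let $\delta$ be the supremum of the lengths of the $\OD_A$ prewellorders. The previous proof shows that the $\OD_A$ sets of reals are Wadge bounded. So $\delta<\Theta$, and their canonical enumeration $B$ belongs to $L(C,\bR)$ whenever $C\subseteq\bR$ has large enough Wadge rank. Let $Z$ be an $\OD$ set of ordinals coding $V_{\delta+1}^{\HOD}$. The model $N=L(Z,C,\bR)$ satisfies $\AD+\DC$. It is an $\OD$ class, as it depends only on $Z$ and the rank of $C$. Thus $\Theta_{Z,B}^N=\delta$ and $V_{\delta+1}^{\HOD}\subseteq\HOD_Z^N\subseteq\HOD$. So $\delta$ is Woodin in $\HOD$.
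\end{proof}

\subsection{Expanding structures}\label{subsec:expand}

Say that a set generic extension $W$ of $V$ \emph{expands sets of reals} if for every $A\subseteq\bR^n$ in $V$ there are $T_0,T_1\in V$ with $p[T_0]=A$ whose projections are complementary in $W$. Then $A^W=p[T_0]^W$ does not depend on the trees.

In the universally Baire case every set generic extension expands sets of reals. In general, every extension by a countable poset does. To see this, let $T_0,T_1$ be complementing in $V$ and let $\tau$ be a nice name for a real. Below every condition there are generics over $L[T_0,T_1,\tau]$ in $V$, where we code the poset on $\omega$ and include it in $\tau$. So it is forced over that model, and hence over $V$, that $\tau\in p[T_0]\cup p[T_1]$.

\begin{lemma}
If $W$ expands sets of reals, then $(\bR^V,A_1,\dots,A_n)\prec(\bR^W,A_1^W,\dots,A_n^W)$ for all relations $A_1,\dots,A_n\in V$.
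\end{lemma}
\begin{proof}
Consider statements built from the relations and their complements by conjunction, disjunction, number quantifiers and existential real quantifiers. Each of them says that a tree on ordinals is illfounded, so it is absolute. It follows that expansion commutes with Boolean operations and substitution.

Let $B$ be the projection of $A\subseteq\bR^2$, let $f$ uniformize $A$, and let $C(x,n,m)$ say that $f(x)(n)=m$. The universal closures of
\begin{gather*}
A(x,y)\to B(x),\qquad B(x)\to\forall n\,\exists m\,C(x,n,m),\\
B(x)\wedge\forall n\,C(x,n,y(n))\to A(x,y)
\end{gather*}
are negations of statements as above. So they hold in $W$, and $B^W$ is the projection of $A^W$.
\end{proof}

Let $Y$ be a transitive image of $\bR$ which is closed under countable subsets. Expanding a coding of $Y$ by reals gives a structure $Y^W$ and a map $j\colon Y\to Y^W$, which is elementary for all relations on $Y$. Two codings give canonically isomorphic results, since the relation between them expands too. We use the following consequences of elementarity.
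\begin{itemize}
\item If $y\in Y$ is countable, then the members of $j(y)$ are the $j(z)$ for $z\in y$.
\item The countable ordinals of $Y^W$ have order type $\omega_1^W$, and we identify them with true ordinals. A code for such an ordinal can be computed in $W$ from any real coding a wellorder of that length.
\item Every $\omega$-sequence of codes in $W$ enumerates the members of an element of $Y^W$.
\end{itemize}

\subsection{Ordinal definable Boolean algebras}\label{subsec:od}

Let $\bP$ be an $\OD_z$ preorder. A condition \emph{decides} a regular open set $O$ if it lies in $O$ or in its Boolean complement $\neg O$. The $\OD_z$ regular open subsets of $\bP$ form a Boolean algebra. We identify it with its canonical copy on an ordinal, which is a complete Boolean algebra of $\HOD_z$.

A filter $K\subseteq\bP$ is \emph{$z$-generic} if it meets all $\OD_z$ dense sets. The elements of the algebra which meet $K$ then form a $\HOD_z$-generic filter. We write $N_z[K]$ for the resulting extension of $\HOD_z$.

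In a generic extension, ``definable'' always allows ordinal parameters and a predicate for $V$. If $K$ is $V$-generic, then $N_z[K]$ is the class of sets hereditarily definable in $V[K]$ from $K$ and $z$. Indeed, a set of ordinals so definable is given by an $\OD_z$ sequence of truth values.

The forcing theorem over $\HOD_z$ yields a \emph{transfer principle}. Suppose a statement about names in $\HOD_z$ holds in $N_z[K]$ for all $V$-generic $K$ containing $q$. Then $q$ belongs to its truth value, so it holds in $N_z[K]$ for all $z$-generic $K$ containing $q$. The statement may mention $\OD_z$ subclasses of $\HOD_z$.

\section{Getting a Radin forcing}

\subsection{Points and conditions}

For $\beta<\Theta$ let $Y_\beta$ be the least set which is closed under countable subsets and includes every transitive set coded by a set of reals of Wadge rank below $\beta$. It is transitive and $\OD$. It is an image of $\bR$, because its elements are coded by countable wellfounded trees labeled with reals. Let $X=\bigcup_{\beta<\Theta}Y_\beta$. Then $X$ includes every transitive image of $\bR$, and every set of reals is the projection of a tree in $X$.

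We define \emph{levels} $X_\xi$, starting with $X_0=Y_0$. Given $X_\xi$, let
\begin{itemize}
\item $\cA_\xi$ be the algebra of subsets of $X_\xi$ which are ordinal definable from an element of $X_\xi$,
\item $\delta_\xi$ be the least Woodin cardinal of $\HOD$ above $\omega_1$ and above the order type of the family of $\OD$ subsets of $X_\xi\times\cA_\xi$, and
\item $\cH_\xi=H(\delta_\xi^+)^{\HOD}$.
\end{itemize}
By Lemmas \ref{lem:bound} and \ref{lem:woodins} and the Coding Lemma, some $Y_\beta$ includes $X_\xi\cup\cA_\xi\cup\{\cH_\xi\}$. Let $X_{\xi+1}$ be the least one. At a limit stage take the least $Y_\beta$ including all earlier levels, and stop if there is none. This gives a strictly increasing $\OD$ sequence $(X_\xi\mid\xi<\Omega)$ with union $X$. The ordinal $\Omega$ is a limit, and $\cf(\Omega)=\cf(\Theta)$.

A set $x$ is \emph{closed} if its finite subsets are elements of $x$ and, for every countable $y\in x$, we have $y\subseteq x$ and the strict supremum of $y\cap\omega_1$ is in $x$. The sets $X_\xi$ and $X$ are closed. For $a\in X$ the least closed set $\clo(a)$ containing $a$ is countable.

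\begin{definition}
A \emph{point} is a triple $v=(x_v,F_v,c_v)\in X$ such that $x_v$ is countable and closed, and $F_v$ is a nonempty countable family of $\OD_v$ subsets of $x_v$. We call $c_v$ the \emph{label} of $v$ and put $\kappa_v=x_v\cap\omega_1$.
\end{definition}

If $w\in x_v$ is a point, then $x_w\cup F_w\subseteq x_v$ and $\kappa_w<\kappa_v$. The next two definitions form a simultaneous recursion on rank.

\begin{definition}
A \emph{system} is a pair $S=(x,F)$, where $x$ is closed and $F$ is a nonempty family of sets of good points in $x$ which is closed under intersections. Let $a\in x$. A \emph{stem above $a$} is a sequence
\[ d=((v_1,B_1),\dots,(v_n,B_n))\in x \]
of good points $v_s$ and sets $B_s\in F_{v_s}$ such that $v_{s-1}\in x_{v_s}$ for all $s$, where $v_0=a$. The conditions of $\bP_S^a$ are the pairs $p=(d,A)$ with $d$ a stem above $a$ and $A\in F$. The \emph{points of $p$} are $v_1,\dots,v_n$. Writing $B_{n+1}=A$, let
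\[ [p]=\{v_1,\dots,v_n\}\cup\bigcup_{s\leq n}\{w\in B_{s+1}\mid v_s\in x_w\}. \]
We let $q\leq p$ if every point of $p$ is a point of $q$ and $[q]\subseteq[p]$.
\end{definition}

We write $\pure A$ for $(\emptyset,A)$, write $\bP_v^a$ for the forcing of the system $(x_v,F_v)$, and omit $a$ if $a=\emptyset$.

\begin{definition}
A point $v$ is \emph{good} if $(x_v,F_v)$ is a system and the following hold for all $a\in x_v$.
\begin{enumerate}
\item[(G1)] For every $\OD_{v,a}$ family $(O_b\mid b\in\clo(a))$ of regular open subsets of $\bP_v^a$, some $\pure B$ decides every $O_b$.
\item[(G2)] Every $\OD_{v,a}$ subset of $\clo(a)$ is $\OD_a$.
\end{enumerate}
\end{definition}

Conditions with the same points are compatible. If $b\in\clo(a)$, then $\bP_S^{(a,b)}=\bP_S^a$. For $r=(d,B)\in\bP_v^a$ and $q=(e,A)\in\bP_S^v$ let
\[ r\cat v\cat q=(d\cat(v,B)\cat e,A). \]
This identifies $\bP_v^a\times\bP_S^v$ with the open set of conditions in $\bP_S^a$ which have $v$ as a point. So if $v$ is a point of a generic $K$, that is, of a condition in $K$, then $K$ factors into mutually generic filters $K_v\subseteq\bP_v^a$ and $K^v\subseteq\bP_S^v$. Note that $\bP_v^a\subseteq\clo(v)$, and that $v$ is definable from $K$ and the ordinal $\kappa_v$.

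\subsection{Measures}

\begin{definition}
Let $F$ be a nonempty $\OD$ family of $\OD$ subsets of $X_\xi$. A \emph{$\xi$-measure over $F$} is an $\OD$ ultrafilter $U$ of $\cA_\xi$ with the following properties.
\begin{enumerate}
\item[(M1)] For every $a\in X_\xi$, almost every $v$ is a point with $a\in x_v$.
\item[(M2)] If $R\in\cA_\xi$ is a relation whose sections $R_a$, $a\in X_\xi$, are all in $U$, then almost every $v$ belongs to $R_a$ for all $a\in x_v$.
\item[(M3)] If $A\in F$, then $A\cap x_v\in F_v$ for almost every $v$.
\item[(M4)] If $f\in\cA_\xi$ is a function and $f(v)\in F_v$ almost everywhere, then there is $A\in F$ with $f(v)=A\cap x_v$ almost everywhere.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:exist}
For all such $\xi$ and $F$ there is a $\xi$-measure over $F$.
\end{lemma}
\begin{proof}
Note that $F\subseteq X_{\xi+1}$. Push the $\OD$ normal fine ultrafilter on $\Pot_{\omega_1}(X_{\xi+1})$ forward along the map
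\[ x\mapsto(x\cap X_\xi,\{A\cap x\mid A\in F\cap x\},\emptyset). \]
By fineness and normality the value is almost always a point, and (M1)--(M3) hold. For (M4), use normality to fix the element $A\in F\cap x$ which gives the value of $f$.
\end{proof}

We view $(X_\xi,F)$ and $(x_v,F_v)$ as two-sorted structures, with membership between the sorts.

\begin{lemma}\label{lem:los}
Let $U$ be a $\xi$-measure over $F$ and let $a\in X_\xi$. Suppose $v\mapsto P_v$ is an $\OD_a$ assignment of a relation on $(x_v,F_v)$. Let $P(\vec b,\vec A)$ hold if $P_v(\vec b,\vec A\cap x_v)$ holds almost everywhere. Then $P$ is $\OD_a$, and for every formula $\varphi$,
\[ (X_\xi,F,P)\models\varphi(\vec b,\vec A)\iff(x_v,F_v,P_v)\models\varphi(\vec b,\vec A\cap x_v)\text{ almost everywhere.} \]
\end{lemma}
\begin{proof}
Use induction on $\varphi$. Atomic formulas are handled by (M1) and (M3), and existential quantifiers of the first sort by (M2). For an existential quantifier of the second sort, let $f(v)$ be the least witness in the canonical wellorder of $\OD_v$ and apply (M4).
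\end{proof}

The lemma applies equally to finitely many relations, among which we may include the traces on $x_v$ of $\OD$ relations on $X_\xi$. Together with (M2) it shows that $x_v$ is almost always an elementary substructure of $X_\xi$ for such relations.

It also gives a \emph{reflection principle}. Suppose that for every $a\in X_\xi$ and every $\OD_a$ relation $P$ we have $(X_\xi,F,P)\models\varphi(a)$. Then for almost all $v$, we have $(x_v,F_v,P)\models\varphi(a)$ for every $a\in x_v$ and every $\OD_{v,a}$ relation $P$. Otherwise we could fix $a$ by (M2) and apply the lemma to the least counterexamples $P_v$. The same holds without the parameter $a$.

\subsection{The Prikry property}

A \emph{measure sequence} is an $\OD$ sequence $((\ell(k),U_k)\mid k<i)$, with $\ell$ nondecreasing, such that each $U_k$ is an $\ell(k)$-measure over $F_k$ concentrating on good points. Here, for $k\leq i$, we let $X_{<k}=\bigcup_{m<k}X_{\ell(m)}$, and $F_k$ is the family of all $\OD$ sets $A\subseteq X_{<k}$ of good points such that $A\cap X_{\ell(m)}\in U_m$ for all $m<k$. In particular $F_0=\{\emptyset\}$.

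If $A\in F_i$ and $k<i$, then $A\cap X_{<k}\in F_k$. Hence
\begin{equation}\label{eq:coh}
\text{$U_k$-almost every $v$ lies in $A$ and has a set $B\in F_v$ with $B\subseteq A$.}
\end{equation}

Fix a measure sequence of length $i$. Let $S=(x,F_i)$, where $x$ is $X$ or a level including $X_{<i}$. Call an $\OD_b$ set $Z$ \emph{large above $b$} if $Z\cap X_{\ell(k)}\in U_k$ for every $k<i$ with $b\in X_{\ell(k)}$.

\begin{lemma}\label{lem:diag}
For every $\OD$ family $(Z_b\mid b\in X)$ there is $A\in F_i$ such that $w\in Z_b$ whenever $w\in A$, $b\in x_w$, and $Z_b$ is large above $b$.
\end{lemma}
\begin{proof}
The set of all good $w\in X_{<i}$ with this property is $\OD$. By (M2) it has measure one for each $U_k$.
\end{proof}

A family which is $\OD_a$ becomes part of an $\OD$ family if we let $a$ vary and add it to the index. We apply the lemma in this way without comment.

\begin{lemma}\label{lem:key}
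Let $O$ be an $\OD_a$ regular open subset of $\bP_S^a$. Let $Y$ be the set of $v$ such that some condition in $O$ has $v$ as its only point. If $a\in X_{\ell(k)}$ and $Y\cap X_{\ell(k)}\in U_k$ for some $k<i$, then $O$ contains a condition $\pure A$.
\end{lemma}
\begin{proof}
For $v\in Y$ let $(B_v,A_v)$ be least such that $p_v=\pure{B_v}\cat v\cat\pure{A_v}\in O$. By (M4) there is $D\in F_k$ such that
\[ Z_1=\{v\in Y\cap X_{\ell(k)}\mid B_v=D\cap x_v\}\in U_k. \]
Let $Z_0$ be the set of $w\in D$ such that $D$ includes a member of $F_w$. Let $Z_2$ be the set of points $w$ with the following property: for all $b\in x_w\cap X_{\ell(k)}$ and $C\in F_w$ there is $y\in Z_1\cap C$ such that $b\in x_y$ and $C$ includes a member of $F_y$.

By \eqref{eq:coh}, $Z_0$ has measure one for $U_m$ when $m<k$. If $k<m<i$, then by \eqref{eq:coh} and (M1) the structure $(X_{\ell(m)},F_m)$ has the property defining $Z_2$. So $Z_2$ has measure one for $U_m$ by Lemma \ref{lem:los}. Thus $Z_0\cup Z_1\cup Z_2$ is large above $a$. By Lemma \ref{lem:diag} there is $A\in F_i$ such that every $w\in A$ with $a\in x_w$ satisfies
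\[ w\in Z_0\cup Z_1\cup Z_2\quad\text{and}\quad w\in A_v\text{ for all }v\in Y\cap x_w. \]

It suffices to show that $O$ is dense below $\pure A$. Let $q\leq\pure A$ have stem $((w_1,C_1),\dots,(w_n,C_n))$ and last coordinate $A'$. Let $s$ be least with $w_s\notin Z_0$, and let $s=n+1$ if there is no such point. Shrink $C_1,\dots,C_{s-1}$ to subsets of $D$. Let $b=w_{s-1}$, or $b=a$ if $s=1$. Then $b\in X_{\ell(k)}$. We arrange that the point after $b$ is some $y\in Z_1$.
\begin{itemize}
\item If $s\leq n$ and $w_s\in Z_1$, let $y=w_s$.
\item If $s\leq n$ and $w_s\notin Z_1$, then $w_s\in Z_2$. Take $y$ as in the definition of $Z_2$ for $b$ and $C_s$. Insert it before $w_s$, with a member of $F_y$ included in $C_s$.
\item If $s=n+1$, use \eqref{eq:coh} and (M1) for $U_k$ to find $y\in Z_1\cap A'$ with $b\in x_y$. Append it, with a member of $F_y$ included in $A'$.
\end{itemize}
Finally intersect the set attached to $y$ with $B_y$, and call the resulting condition $q'\leq q$. The members of $[q']$ below $y$ lie in $D\cap x_y=B_y$. Those above $y$ lie in $A_y$, by the choice of $A$. So $q'\leq p_y$ and $q'\in O$.
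\end{proof}

\begin{lemma}\label{lem:prikry}
Let $a\in x$ and $\beta<\omega_1$. For every $\OD_a$ family $(O_b\mid b\in\clo(a)\times\beta)$ of regular open subsets of $\bP_S^a$, some $\pure A$ decides every $O_b$.
\end{lemma}
\begin{proof}
First consider a single $\OD_a$ set $O$. For $O'\in\{O,\neg O\}$, call a stem $d$ \emph{$O'$-positive} if $(d,A)\in O'$ for some $A$. The conditions $q\in\bP_S^{(a,d)}$ which give an element of $O'$ when appended to $d$ form a regular open set. Apply Lemma \ref{lem:key} to this set. It shows that if $d$ is not $O'$-positive, then the set of $v$ for which no $d\cat(v,B)$ is $O'$-positive is large above $(a,d)$.

By Lemma \ref{lem:diag} there is $A$ such that, for both choices of $O'$ and all $v\in A$, if $d\cat(v,B)$ is $O'$-positive then so is $d$. Some extension of $\pure A$ lies in $O$ or in $\neg O$, and its points are in $A$. Removing them one at a time, we see that the empty stem is $O$-positive or $\neg O$-positive.

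Now consider the family. For $b=(e,\alpha)$ the set $O_b$ is $\OD_{(a,e)}$, and $\bP_S^{(a,e)}=\bP_S^a$. So there is a least $A_b$ such that $\pure{A_b}$ decides $O_b$. If $a\in X_{\ell(k)}$, then $U_k$-almost every $x_w$ includes the countable set $\clo(a)\times\beta$. By (M2), $\bigcap_bA_b$ is large above $a$. Apply Lemma \ref{lem:diag} once more.
\end{proof}

\begin{lemma}\label{lem:good}
If $X_{<i}\subseteq X_\xi$, then every $\xi$-measure $U$ over $F_i$ concentrates on good points.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:los}, $(x_v,F_v)$ is almost always a system. The forcings $\bP_v^a$ are uniformly definable over $(x_v,F_v)$ from traces of $\OD$ relations, namely those describing stems and their contribution to $[p]$. So (G1) follows from Lemma \ref{lem:prikry} for $(X_\xi,F_i)$ and the reflection principle.

Suppose (G2) fails almost everywhere. By (M2) it fails for a fixed $a$. Let $Z_v\subseteq\clo(a)$ be the least counterexample, and let $Z$ be the set of $b$ which belong to almost all $Z_v$. Then $Z$ is $\OD_a$, and $Z_v=Z$ almost everywhere by (M2). This is a contradiction.
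\end{proof}

We now build the measure sequence that we use, level by level. On reaching level $\xi<\Omega$ with a sequence of length $i$, append the least $\xi$-measure over $F_i$. It exists by Lemma \ref{lem:exist}. After that, as long as some $\xi$-measure over the current $F_i$ does not include $F_i$, append the least such measure. Each of these further steps strictly shrinks a family of $\OD$ subsets of $X_\xi$, so the process stops. By Lemma \ref{lem:good} we have a measure sequence at every step.

Let $F^\xi$ be the family $F_i$ reached at the end of level $\xi$. It has the following \emph{maximality property}:
\begin{equation}\label{eq:max}
\text{every $\xi$-measure over $F^\xi$ includes $F^\xi$.}
\end{equation}
Let $U^\xi$ be the first measure of level $\xi+1$. It is a $(\xi+1)$-measure over $F^\xi$.

From now on $\bP^a$ denotes the forcing of the system $(X,F_i)$, where $i$ is the length of the whole sequence, and $\bP=\bP^\emptyset$. By \eqref{eq:coh}, every condition can be extended by a last point $v$ such that $x_v$ contains a prescribed element of $X$.

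\subsection{Definable sets in the extension}

\begin{lemma}\label{lem:tail}
Let $K\subseteq\bP^a$ be $V$-generic. If $Z\subseteq\clo(a)$ is definable in $V[K]$ from $K$ and $a$, then $Z\in V$ and $Z$ is $\OD_a$.
\end{lemma}
\begin{proof}
We show the following by induction on $n$, for all $a$ simultaneously. If $\dot Z$ is an $\OD_a$ name for a subset of $\clo(a)$ and $p$ has $n$ points, then some condition with the same points forces $\dot Z$ to equal an $\OD_a$ set. This suffices, as such a condition is compatible with $p$.

The case $n=0$ is Lemma \ref{lem:prikry}. Otherwise let $w$ be the first point of $p$ and let $a'=(a,w)$, so that $\bP^{a'}=\bP^w$. In the extension by $\bP^w$ let $\tau$ be the set of pairs $(b,r)$ such that $r\in\bP_w^a$ forces $b\in\dot Z$. This is a subset of $\clo(a')$ with an $\OD_{a'}$ name. By induction, some $q\in\bP^w$ with the remaining points of $p$ forces $\tau$ to equal an $\OD_{a'}$ set $\tau_0$.

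By (G1), some $\pure B\in\bP_w^a$ decides all sections of $\tau_0$. The set $Z_0=\{b\mid(b,\pure B)\in\tau_0\}$ is $\OD_{w,a}$, hence $\OD_a$ by (G2). The condition $\pure B\cat w\cat q$ forces $\dot Z=Z_0$.
\end{proof}

\begin{corollary}\label{cor:capture}
Let $K\subseteq\bP^a$ be $V$-generic, let $w$ be a point of $K$, and let $z\in x_w$. If $Z\subseteq\clo(w)$ is definable from $K$, $a$ and $z$, then there is an $\OD_{a,z,w}$ set $\tau\subseteq\clo(w)\times\bP_w^a$ in $V$ such that $Z=\{b\mid\exists r\in K_w\,(b,r)\in\tau\}$.
\end{corollary}
\begin{proof}
Apply Lemma \ref{lem:tail} to $K^w\subseteq\bP^{(a,z,w)}$ and the set of $(b,r)$ such that $r$ forces $b\in\dot Z$ over $V[K^w]$.
\end{proof}

\section{Getting the large cardinals}

Let $\bB$ be the algebra of $\OD$ regular open subsets of $\bP$. In this section $G\subseteq\bP$ is $V$-generic and $M=N_\emptyset[G]$. Thus $M$ is a $\bB$-generic extension of $\HOD$, and it consists of the sets hereditarily definable from $G$.

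\subsection{Special points}

Fix $\xi<\Omega$ and write $F=F^\xi$, $\delta=\delta_\xi$ and $\cH=\cH_\xi$. Let $\bQ$ be the forcing of the system $(X_\xi,F)$. Note that $\bQ\subseteq X_{\xi+1}$. Let $\bC\in\cH$ be the algebra of $\OD$ regular open subsets of $\bQ$. It has size less than $\delta$.

For a good point $v\in X_\xi$, a condition $r\in\bP_v$ and $O\in\bC$, write
\[ r\Vdash_vO\iff r\cat v\cat\pure A\in O\text{ for some }A\in F. \]
For $\beta,\alpha<\omega_1$ let $\Lambda(\beta,\alpha)\in\bC$ be the truth value of the following statement: the $\bQ$-generic has a point $v$ with $\kappa_v=\beta$, and its lower factor at $v$ contains some $r$ with $(\alpha,r)\in c_v$. The function $\Lambda$ is $\OD$, so $\Lambda\in\cH$.

\begin{lemma}\label{lem:forces}
Let $v\in X_\xi$ be good.
\begin{enumerate}
\item For $r\in\bP_v$ the set $\{O\mid r\Vdash_vO\}$ is a proper filter on $\bC$. It increases when $r$ is strengthened.
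\item Suppose $\beta<\omega_1$ and $(O_\alpha\mid\alpha<\beta)\in\cH$ has supremum $1$ in $\bC$. Then densely many $r\in\bP_v$ satisfy $r\Vdash_vO_\alpha$ for some $\alpha$.
\item If $(d,A)\in O$, $d\in x_v$, $v\in A$ and $A\cap x_v\in F_v$, then $(d,A\cap x_v)\Vdash_vO$.
\item If $r$ extends some $r'\in\bP_v$ with $(\alpha,r')\in c_v$, then $r\Vdash_v\Lambda(\kappa_v,\alpha)$. If $r$ is incompatible with all such $r'$, then $r\Vdash_v\neg\Lambda(\kappa_v,\alpha)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Items (1), (3) and (4) follow from the definitions. For (2), Lemma \ref{lem:prikry} gives $A\in F$ such that $\pure A$ decides all the regular open sets $\{q\mid r\cat v\cat q\in O_\alpha\}$, for $r\in\bP_v$ and $\alpha<\beta$. Given $r_0$, extend $r_0\cat v\cat\pure A$ to a condition $r\cat v\cat q$ in some $O_\alpha$. Then $r\cat v\cat\pure A\in O_\alpha$.
\end{proof}

Expand $(X_{\xi+1},\in)$ by constants for $X_\xi$, $\omega_1$, $\cH$, $\bC$ and $\Lambda$. Add predicates for $\cA_\xi$, for $F$, for the points and the good points, for $\bQ$ and its order, and for membership of conditions in elements of $\bC$. This structure is $\OD$.

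\begin{definition}
A good point $u\in X_{\xi+1}$ is \emph{$\xi$-special} if the following hold.
\begin{enumerate}
\item[(S1)] $x_u$ is an elementary substructure of this structure, and $F_u=\{A\cap x_u\mid A\in F\cap x_u\}$.
\item[(S2)] For every $\OD_u$ set $\tau\subseteq(\delta\times\bQ)\cap x_u$ there is $f\colon\delta\to\bC$ in $\cH\cap x_u$ such that, for all $\alpha\in\delta\cap x_u$, the set $f(\alpha)\cap x_u$ is the regular open hull of the section $\tau_\alpha$ in $\bQ\cap x_u$.
\item[(S3)] Suppose $t\subseteq x_u$ is $\OD_u$, and $(x_u,t)$ satisfies that $t$ is an ultrafilter of $\cA_\xi$ with properties (M1)--(M4) for $F$. Then $F\cap x_u\subseteq t$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:special}
$U^\xi$-almost every point is $\xi$-special.
\end{lemma}
\begin{proof}
Elementarity follows from Lemma \ref{lem:los}. Since $F\subseteq X_{\xi+1}$, (M2) and (M3) give $A\cap x_u\in F_u$ for all $A\in F\cap x_u$, almost everywhere. For the converse inclusion apply (M4) to the least counterexample and use (M1).

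Properties (S2) and (S3) follow from the reflection principle. The statement reflected in (S2) holds because every $\OD$ function from $\delta$ to $\bC$ is in $\cH$. The statement reflected in (S3) is \eqref{eq:max}.
\end{proof}

Say that $u$ is \emph{$\xi$-special in $G$} if it is a $\xi$-special point of $G$ and all earlier points of $G$ lie in $X_\xi$. Fix such a point $u$, and let $\kappa=\kappa_u$ and $K=G^u$.

Let $\bQ_u$ be the set of conditions in $\bP_u$ whose points lie in $X_\xi$. It is open in $\bP_u$ and includes $G_u$. By (S1), the map $(d,A)\mapsto(d,A\cap x_u)$ is an isomorphism from $\bQ\cap x_u$ onto $\bQ_u$. We identify these two orders. Put
\[ g_u=\{O\in\bC\cap x_u\mid O\cap G_u\neq\emptyset\}. \]
Let $\pi\colon\bar\cH\to\cH\cap x_u$ be the inverse of the transitive collapse, and write $\bar y=\pi^{-1}(y)$. Then $\pi(\kappa)=\omega_1^V$ and $\kappa<\bar\delta<\lambda$.

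The filter $\bar g=\pi^{-1}[g_u]$ is $\bar\cH$-generic. Indeed, the union of a maximal antichain of $\bC$ is dense in $\bQ$, and this reflects to $x_u$. Since $\bar\cH$ and $\bar g$ are hereditarily definable from $G$, we have $\bar\cH[\bar g]\subseteq M$.

\begin{lemma}\label{lem:woodin}
$\Pot(\bar\delta)^M\subseteq\bar\cH[\bar g]$, and $\bar\delta$ is Woodin in $M$.
\end{lemma}
\begin{proof}
Let $Z\subseteq\bar\delta$ be in $M$. By Corollary \ref{cor:capture}, $\pi[Z]$ is the value under $G_u$ of an $\OD_u$ name $\tau\subseteq(\delta\cap x_u)\times\bQ_u$. Take $f$ as in (S2). Then $Z=\{\alpha\mid\bar f(\alpha)\in\bar g\}\in\bar\cH[\bar g]$.

The cardinal $\bar\delta$ is Woodin in $\bar\cH$, and it remains so in the small extension $\bar\cH[\bar g]$. This model has the same subsets of $\bar\delta$ as $M$.
\end{proof}

Special points exist cofinally. Given a condition $(d,A)$ and $\beta<\lambda$, choose $\xi$ with $d\in X_\xi$. By Lemma \ref{lem:special} and \eqref{eq:coh} we can append a $\xi$-special point $u$ with $\kappa_u>\beta$. The resulting condition forces that $u$ is $\xi$-special in $G$, because the members of $F_u$ are subsets of $X_\xi$. In particular, $\lambda$ is a limit of Woodin cardinals in $M$.

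\subsection{Extenders from labels}

\begin{lemma}\label{lem:strong}
The cardinal $\kappa$ is ${<}\lambda$-strong in $M$. In the universally Baire case it is strong in $M$.
\end{lemma}
\begin{proof}
Let $\gamma>\kappa$ and let $Y\subseteq\gamma$ be in $M$. Unless we are in the universally Baire case, assume $\gamma<\lambda$. We find an extender in $M$ with critical point $\kappa$ whose ultrapower is wellfounded, contains $Y$, and moves $\kappa$ to at least $\gamma$. Letting $Y$ code a rank initial segment of $M$ then proves the lemma.

Put $\gamma'=(\gamma^+)^M+1$. Fix a definition of $Y$ from $G$, and hence a name $\dot Y$. Let
\[ c=\{(\alpha,r)\in\gamma\times\bQ_u\mid r\text{ forces }\alpha\in\dot Y\text{ over }V[K]\}. \]
This set is definable in $V[K]$ from $K$ and $u$.

We choose an extension $W$ of $V$. In the universally Baire case let $W=V[K][h]$, where $h\subseteq\Col(\omega,\gamma')$ is generic over $V[G]$. Otherwise $\gamma'<\lambda$. In that case let $W=V[K_w]$, where $w$ is a point of $K$ with $\gamma'\in x_w$. Then $c\in W$ by Corollary \ref{cor:capture}. In both cases $W$ expands sets of reals, $c\in W$, the ordinal $\gamma'$ is countable in $W$, and $G_u$ is generic over $W$.

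Let $j\colon X_{\xi+1}\to X_{\xi+1}^W$ be as in Section \ref{subsec:expand}. There is $c^*\in j(X_\xi)$ whose members are the pairs $(\alpha,j(r))$ for $(\alpha,r)\in c$. Let
\[ u^*=(j(x_u\cap X_\xi),\,j(F_u),\,c^*). \]
In $V$, the triple $(x_u\cap X_\xi,F_u,c')$ is a point for every $c'\in X_\xi$, because the members of $F_u$ are traces of $\OD$ sets. So $u^*\in j(X_\xi)$ is a point in the sense of $X_{\xi+1}^W$. We have $\kappa_{u^*}=\kappa$, and the conditions of $\bP_{u^*}$ are the $j(r)$ for $r\in\bQ_u$.

Truth in $X_{\xi+1}^W$ does not depend on the coding or on the trees. In the universally Baire case, by homogeneity, truth about $u^*$, ordinals below $\gamma'$ and values of $j$ does not depend on $h$ either. So in both cases we have:
\begin{equation}\label{eq:def}
\parbox{0.82\textwidth}{for each formula with $\OD$ predicates, the set of $(y,\vec\alpha)\in x_u\times(\gamma')^{<\omega}$ such that $X_{\xi+1}^W$ satisfies it at $(u^*,j(y),\vec\alpha)$ is definable in $V[K]$ from $K$ and $u$.}
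\end{equation}

\begin{claim}\label{cl:type}
$u^*\in j(A)$ for every $A\in F\cap x_u$.
\end{claim}
\begin{proof}
Let $t=\{A\in\cA_\xi\cap x_u\mid u^*\in j(A)\}$. By \eqref{eq:def} and Lemma \ref{lem:tail}, $t$ belongs to $V$ and is $\OD_u$. We verify the hypothesis of (S3).

Clearly $t$ is an ultrafilter of $\cA_\xi\cap x_u$. The members of $x_{u^*}$ are exactly the $j(a)$ for $a\in x_u\cap X_\xi$. This gives (M1) and (M2) in $(x_u,t)$. By (S1), the members of $F_{u^*}$ are exactly the sets
\[ j(A\cap x_u)=j(A)\cap x_{u^*}\qquad(A\in F\cap x_u). \]
This gives (M3). It also gives (M4): if $j(f)(u^*)\in F_{u^*}$, then $j(f)(u^*)=j(A)\cap x_{u^*}$ for some $A\in F\cap x_u$. Now (S3) yields $F\cap x_u\subseteq t$.
\end{proof}

In particular $u^*$ is good in $X_{\xi+1}^W$, so Lemma \ref{lem:forces} applies to it there. Let
\[ \Gamma=\{O\in j(\bC)\mid j(r)\Vdash_{u^*}O\text{ for some }r\in G_u\}. \]
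By Lemma \ref{lem:forces}(1), $\Gamma$ is a proper filter. The dense sets given by Lemma \ref{lem:forces}(2) belong to $W$, so $G_u$ meets them. Hence $\Gamma$ is an ultrafilter, and it meets every sequence in $j(\cH)$ which has supremum $1$ and length below $j(\omega_1)$. By Lemma \ref{lem:forces}(3) and Claim \ref{cl:type}, $j[g_u]\subseteq\Gamma$.

Let $N$ be the quotient by $\Gamma$ of the $j(\bC)$-valued model built over $j(\cH)$. It may be illfounded. The Boolean-valued model is full, so for names $\dot y\in\cH\cap x_u$ the rule
\[ \sigma\big(\pi^{-1}(\dot y)^{\bar g}\big)=[j(\dot y)]_\Gamma \]
defines an elementary embedding $\sigma\colon\bar\cH[\bar g]\to N$. By the genericity of $\Gamma$ just noted, the check names for ordinals below $j(\omega_1)$ represent an initial segment of the ordinals of $N$. We identify it with $\omega_1^W$. Then $\sigma\restriction\kappa$ is the identity and $\sigma(\kappa)>\gamma'$.

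By Lemma \ref{lem:woodin} all subsets of $\kappa^{<\omega}$ in $M$ lie in the domain of $\sigma$. For $a\in(\gamma')^{<\omega}$ let
\[ E_a=\{Z\in\Pot(\kappa^{|a|})^M\mid a\in\sigma(Z)\}, \]
and let $E=(E_a\mid a\in(\gamma')^{<\omega})$.

\begin{claim}\label{cl:E}
$E\in M$. Moreover, there is $Z_0\subseteq\kappa\times\kappa$ in $M$ such that $Y=\{\alpha<\gamma\mid(\kappa,\alpha)\in\sigma(Z_0)\}$.
\end{claim}
\begin{proof}
Every $Z\in\Pot(\kappa^n)^M$ has the form $\{s\mid\bar f(s)\in\bar g\}$ for some $f\colon\omega_1^n\to\bC$ in $\cH\cap x_u$. For such $f$,
\[ a\in\sigma(Z)\iff j(r)\Vdash_{u^*}j(f)(a)\text{ for some }r\in G_u. \]
By \eqref{eq:def}, $E$ is definable in $V[G]$ from $G$. Hence $E\in M$.

Let $Z_0$ be the set given by $f=\Lambda$, and let $\alpha<\gamma$. If $\alpha\in Y$, then $(\alpha,r)\in c$ for some $r\in G_u$. If $\alpha\notin Y$, then some $r\in G_u$ is incompatible with every $r'$ such that $(\alpha,r')\in c$. So Lemma \ref{lem:forces}(4) shows that $j(\Lambda)(\kappa,\alpha)\in\Gamma$ if and only if $\alpha\in Y$.
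\end{proof}

By elementarity of $\sigma$, the $E_a$ form a compatible system of ultrafilters. Inside $M$, form the possibly illfounded ultrapower $i_E\colon M\to\Ult(M,E)$. If $f\colon\kappa^n\to\kappa$ is in $M$ and $\sigma(f)(a)<\alpha<\gamma'$, then $\sigma(f)(a)$ is an ordinal $\beta<\alpha$, and $[a,f]=[(\beta),\mathrm{id}]$. So the classes $[(\alpha),\mathrm{id}]$ for $\alpha<\gamma'$ form an initial segment of the ordinals of the ultrapower, which we identify with $\gamma'$. It follows that $i_E$ has critical point $\kappa$, that $i_E(\kappa)\geq\gamma'$, and that $i_E(Z)$ and $\sigma(Z)$ agree on $(\gamma')^{<\omega}$ for all $Z\subseteq\kappa^{<\omega}$ in $M$. The same holds for $E\restriction\gamma$, with $\gamma$ in place of $\gamma'$. By Claim \ref{cl:E}, $Y\in\Ult(M,E\restriction\gamma)$. The following standard argument finishes the proof.

\begin{claim}
$\Ult(M,E\restriction\gamma)$ is wellfounded.
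\end{claim}
\begin{proof}
Work in $M$. If the claim fails, there are $s\in\gamma^\omega$, an increasing sequence of integers $l_n$, and functions $f_n$ such that $[s\restriction l_{n+1},f_{n+1}]\in[s\restriction l_n,f_n]$ for all $n$. Let $T$ be the tree of $s'\in\kappa^{<\omega}$ such that $f_{n+1}(s'\restriction l_{n+1})\in f_n(s'\restriction l_n)$ whenever $l_{n+1}\leq|s'|$. Then $T$ is wellfounded, and $s$ is a branch of $i_E(T)\cap\gamma^{<\omega}$.

In $\Ult(M,E)$ the latter tree has a rank function with values below the successor of $\gamma$. The ordinal $(\gamma^+)^M$ is in the wellfounded part of $\Ult(M,E)$, and it is a cardinal there because the ultrapower is definable in $M$. So the ranks along $s$ form a descending sequence of true ordinals, which is absurd.
\end{proof}
This proves Lemma \ref{lem:strong}.
\end{proof}

\begin{lemma}\label{lem:otp}
If $\cf(\Theta)>\omega$, then the ordinals $\kappa_u$, for $u$ special in $G$, have order type $\lambda$.
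\end{lemma}
\begin{proof}
Let $\beta<\lambda$ and let $p$ be a condition. Let $a$ be its last point, or $\emptyset$ if there is none, and choose $\eta$ with $a\in X_\eta$. Since $\cf(\Omega)>\omega$, we have $\eta+\beta<\Omega$.

For $\alpha<\beta$ let $O_\alpha\subseteq\bP^a$ be the truth value of the statement that some point is $(\eta+\alpha)$-special in the generic. For $U^{\eta+\alpha}$-almost every $u$, the conditions with $u$ as their only point belong to $O_\alpha$. By Lemma \ref{lem:key}, $O_\alpha$ contains a condition with empty stem. By Lemma \ref{lem:prikry} a single $\pure A$ lies in all the $O_\alpha$.

All points before $a$ lie in $X_\eta$, so we obtain an extension of $p$ forcing that for each $\alpha<\beta$ some point is $(\eta+\alpha)$-special in $G$. A $\xi$-special point $u$ has $X_\xi\in x_u$, and so lies in $X_{\xi+1}\setminus X_\xi$. Hence these points appear in increasing order.
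\end{proof}

By the transfer principle, Lemmas \ref{lem:woodin}, \ref{lem:strong} and \ref{lem:otp} prove part (1) of Theorems \ref{thm:main} and \ref{thm:suslin}.

\section{Recovering the sets of reals}

The lower factors $G_u$ of a $V$-generic filter add Cohen reals to $V$. To get exactly the reals of $V$, we construct a filter which is only $\emptyset$-generic and whose lower factors lie in $V$.

\subsection{Stages}

A \emph{stage} is a pair $(z,u)$ with $z\in X$ such that $u$ is $\emptyset$ or a good point, $u\in\clo(z)$ is $\OD_z$, and every level containing $u$ contains $z$. For a stage $(z,u)$ we consider $z$-generic filters on $\bP^u$.

\begin{lemma}\label{lem:vopenka}
Suppose $u$ is $\OD_z$ and $z$ is $\OD_{z'}$, where $z,z'\in X$. If $K\subseteq\bP^u$ is $V$-generic, then $N_{z'}[K]$ is a ${<}\lambda$-generic extension of $N_z[K]$.
\end{lemma}
\begin{proof}
Take a point $w$ of $K$ with $z,z'\in x_w$. By Vop\v enka's theorem in $V[K]$, the model $N_{z'}[K]$ is generic over $N_z[K]$ for the algebra of subsets of $x_w$ definable from $K$ and $z$. By Corollary \ref{cor:capture} each of these subsets has an $\OD_{z,w}$ name contained in the countable set $\clo(w)\times\bP_w^u$. The canonical wellorder of these names has length below $\lambda$ and is definable from $K$ and $z$. So the algebra has size less than $\lambda$ in $N_z[K]$.
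\end{proof}

Let $(z,u)$ be a stage. Suppose $u'$ is a good point with $z,y\in x_{u'}$, and $h\in V$ is a $(z,u')$-generic filter on $\bP_{u'}^u$. Such filters exist below any condition, as there are only countably many dense sets to meet. With $z'=(z,u',h,y)$, the pair $(z',u')$ is again a stage.

For $D\subseteq\bP^u$ let $D/h=\{q\in\bP^{u'}\mid\exists r\in h\ (r\cat u'\cat q\in D)\}$. For a filter $K\subseteq\bP^{u'}$ let $h\cat K$ be the filter on $\bP^u$ generated by the conditions $r\cat u'\cat q$ with $r\in h$ and $q\in K$.

\begin{lemma}\label{lem:step}
If $D$ is $\OD_z$, dense and open, then $D/h$ is $\OD_{z'}$, dense and open. If $K$ is $z'$-generic, then $h\cat K$ is $z$-generic and $N_{z'}[K]$ is a ${<}\lambda$-generic extension of $N_z[h\cat K]$.
\end{lemma}
\begin{proof}
Let $q\in\bP^{u'}$. The set of $r$ such that $r\cat u'\cat q'\in D$ for some $q'\leq q$ is dense in $\bP_{u'}^u$. It is ordinal definable from $z$, $u'$ and the points of $q$. Applying (G2) to these points, from the last to the first, shows that it is $\OD_{z,u'}$. So $h$ meets it. This proves that $D/h$ is dense, and therefore that $h\cat K$ is $z$-generic.

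The generic filter over $\HOD_z$ given by $h\cat K$ is computed from the one given by $K$, by means of the $\OD_{z'}$ map sending $O$ to the regular open hull of $O/h$. So $N_z[h\cat K]\subseteq N_{z'}[K]$. By the transfer principle we may now assume that $K$ is $V$-generic.

We show that $N_{(z,u')}[K]\subseteq N_z[h\cat K]$. A set of ordinals $Z$ in the former model has an $\OD_{z,u'}$ name $\tau_{u'}$. Letting $u'$ vary in its definition gives an $\OD_z$ family of $\bP^w$-names $\tau_w$. Let $O_\alpha$ be the regular open hull of the set of all $r\cat w\cat q\in\bP^u$ such that $\kappa_w=\kappa_{u'}$ and $q\Vdash\alpha\in\tau_w$. A condition has at most one point $w$ with $\kappa_w=\kappa_{u'}$. Hence $\alpha\in Z$ if and only if $h\cat K$ meets $O_\alpha$. The sequence of the $O_\alpha$ is $\OD_z$, so $Z\in N_z[h\cat K]$.

Thus $N_z[h\cat K]$ is a model of $\ZFC$ between $N_{(z,u')}[K]$ and $N_{z'}[K]$. Lemma \ref{lem:vopenka} and the intermediate model theorem \cite[Lemma 15.43]{Je03} finish the proof.
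\end{proof}

The next lemma will show that the derived model has no new sets of reals.

\begin{lemma}\label{lem:trees}
Let $(z,u)$ be a stage and let $\pure A\in\bP^u$. Let $\dot T_0,\dot T_1$ be $\OD_z$ names which are forced to denote a ${<}\lambda$-absolutely complementing pair of trees of $N_z[\dot K]$. Then there are $q\leq\pure A$ and trees $S_0,S_1\in\HOD_z$ such that $p[S_0]$ and $p[S_1]$ partition $\bR^V$, and $q$ forces that
\begin{enumerate}
\item $N_z[\dot K]$ and $\HOD_z$ have the same reals, and
\item $N_z[\dot K]\models p[\dot T_\varepsilon]=p[S_\varepsilon]$ for $\varepsilon=0,1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:vopenka}, every real of $V$ lies in a ${<}\lambda$-generic extension of $N_z[\dot K]$. So it is forced that $p[\dot T_0]$ and $p[\dot T_1]$ partition $\bR^V$.

Let $k$ be least with $u\in X_{\ell(k)}$, and work with the measure $U_k$. Almost every $v$ lies in $A$ and has $z\in x_v$, and all members of its family $F_v$ are subsets of $X_{<k}$. No point $w\in X_{<k}$ has $u\in x_w$. So any condition of $\bP^u$ with first point $v$ forces that $v$ is the first point of the generic, and below it the forcing is a copy of a cone in $\bP^v$. By Lemma \ref{lem:tail} and (G2), such a condition forces (1).

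For $y,y'\in p[T_\varepsilon]$ let $y\leq^\varepsilon_ny'$ mean that the first $n$ entries of the leftmost branch of $T_\varepsilon$ over $y$ are lexicographically at most those over $y'$. By Lemma \ref{lem:prikry} there is a least condition $q_v\leq\pure A$, with $v$ as its only point, which decides the restrictions of $p[\dot T_\varepsilon]$ and of all the $\leq_n^\varepsilon$ to the reals in $x_v$. The decided relations depend on $v$ in an $\OD_z$ way. Let $P_\varepsilon$ and $\preceq_n^\varepsilon$ be their limits along $U_k$. These limits are $\OD_z$. By (M2), for almost all $v$ they agree on $x_v$ with the relations decided by $q_v$.

Every countable set of reals is included in almost every $x_v$. It follows that $P_0$ and $P_1$ partition $\bR$. It also follows that each $\preceq_n^\varepsilon$ is a prewellorder of $P_\varepsilon$, and that these prewellorders form a semiscale on $P_\varepsilon$. Indeed, by $\DC_\bR$ a failure of either property would be witnessed by countably many reals. Then almost every $q_v$ would force the same failure for the leftmost branch norms of $\dot T_\varepsilon$, which is impossible. The tree $S_\varepsilon$ of this semiscale is in $\HOD_z$ and projects to $P_\varepsilon$.

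Finally choose a typical $v$ with $\bR\cap\HOD_z\subseteq x_v$, and let $q=q_v$. Then (2) follows from (1).
\end{proof}

\subsection{The derived model}

\begin{proof}[Proof of part (2) of Theorems \ref{thm:main} and \ref{thm:suslin}]
Work in an extension of $V$ in which a sufficiently large $V_\alpha$ is countable. Enumerate $X$ as $(y_n\mid n<\omega)$. We construct stages $(z_n,u_n)$, filters $h_n\in V$ and conditions $\pure{A_n}\in\bP^{u_n}$. We begin with $z_0=u_0=\emptyset$ and any $A_0$.

For $m<\omega$, the filter $K_m\subseteq\bP^{u_m}$ will be generated by the conditions
\[ r_m\cat u_{m+1}\cat\cdots\cat r_{n-1}\cat u_n\cat\pure{A_n}\qquad(m\leq n,\ r_l\in h_l). \]
A bookkeeping presents, at step $n$, a dense open $\OD_{z_m}$ set $D\subseteq\bP^{u_m}$ and a pair of nice names in $\HOD_{z_{m'}}$ for trees on $\omega\times\lambda$, for some $m,m'\leq n$. Every such dense set and every such pair is presented at some step.

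At step $n$, translate the two names into $\OD_{z_n}$ names for $\bP^{u_n}$, using the maps $O\mapsto O/h_l$ for $m'\leq l<n$. Modify them so that they denote a fixed trivial complementing pair whenever they would not be ${<}\lambda$-absolutely complementing in $N_{z_n}[\dot K]$. Take $q\leq\pure{A_n}$ as in Lemma \ref{lem:trees}. Extend $q$ into the set $D/h_m/\cdots/h_{n-1}$, which is dense by Lemma \ref{lem:step}. Then append a last point $u_{n+1}$ with $z_n,y_n\in x_{u_{n+1}}$. The result has the form $r\cat u_{n+1}\cat\pure{A_{n+1}}$. Choose a $(z_n,u_{n+1})$-generic filter $h_n\in V$ containing $r$, and put $z_{n+1}=(z_n,u_{n+1},h_n,y_n)$.

By construction each $K_n$ is $z_n$-generic, and $K_n=h_n\cat K_{n+1}$. Let $M_n=N_{z_n}[K_n]$. Then $M_0=\HOD[H]$ for a $\HOD$-generic $H\subseteq\bB$, so $\lambda$ is a limit of Woodin cardinals in $M_0$. The models $M_n$ increase and have the following properties.
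\begin{enumerate}
\item[(a)] Each $M_n$ is a ${<}\lambda$-generic extension of every earlier one, by Lemma \ref{lem:step}.
\item[(b)] The reals of $M_n$ lie in $V$, by Lemma \ref{lem:trees}(1) and the transfer principle.
\item[(c)] Every real of $V$ and every tree in $X$ lies in some $M_n$, because $y_n$ is $\OD_{z_{n+1}}$.
\end{enumerate}

Thus each real of $V$ is generic over $M_0$ for a poset of size less than $\lambda$. Any two such reals generate over $M_0$ only reals of $V$, and $\sup_{y\in\bR^V}\omega_1^{M_0[y]}=\lambda$. As $\lambda$ is a strong limit in $M_0$, these are the hypotheses of the standard characterization of the reals of a symmetric collapse, see \cite[Section 3.1]{La04}. It gives an $M_0$-generic $g\subseteq\Col(\omega,{<}\lambda)$ with $\bR^*_g=\bR^V$.

Each $M_n$ and each $M_0[g\restriction\alpha]$ is contained in $M_0[y]$ for some $y\in\bR^V$. So each model of either kind is contained in one of the other kind.

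Let $B\in\Pot(\bR)^V$. Take trees in $X$ projecting to $B$ and its complement. By (c) they lie in some $M_0[g\restriction\alpha]$. Their projections partition $\bR^*_g$, so by homogeneity of the collapse they are ${<}\lambda$-absolutely complementing there. Hence $B\in\Hom^*_g$.

Conversely let $B=p[T_0]\cap\bR^*_g\in\Hom^*_g$, as witnessed by $(T_0,T_1)$. We may assume that this pair is ${<}\lambda$-absolutely complementing in some $M_{m'}$. By taking a Skolem hull of size $\lambda$ that includes $V_\lambda^{M_{m'}}$, we may also assume that the trees are on $\omega\times\lambda$. Names for them are presented at some step $n$. By (a) the pair is still ${<}\lambda$-absolutely complementing in $M_n$, so the modification at that step does not change it.

Lemma \ref{lem:trees} and the transfer principle give trees $S_0,S_1\in V$, complementing in $V$, such that $M_n\models p[T_\varepsilon]=p[S_\varepsilon]$. In $M_n$ we then have
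\[ p[T_0]\cap p[S_1]=\emptyset=p[T_1]\cap p[S_0], \]
and these equations are absolute. The projections of both pairs cover $\bR^V$. Therefore $B=p[S_0]\cap\bR^V\in V$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:transfer}]
Given a model of $T_1$, the model $\HOD[H]$ from Theorem \ref{thm:main} satisfies $T_2$.

Conversely let $M\models T_2$, as witnessed by $\lambda$. The main theorem of \cite{LSW} gives an inner model of the symmetric extension $M(\bR^*_g)$ which includes $\bR^*_g$ and $\Hom^*_g$ and satisfies $\AD+{}$``all sets of reals are universally Baire''. Its sets of reals are Suslin and co-Suslin in $M(\bR^*_g)$, so they all lie in $\Hom^*_g$. Its $L(\Pot(\bR))$ is therefore the derived model, and it satisfies $T_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dc}]
Under $\DC$ we can choose prewellorders of any countably many lengths below $\Theta$ and form their sum. So $\cf(\Theta)>\omega$, and Theorem \ref{thm:main}(1) applies.
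\end{proof}

\end{document}
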